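\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,chngcntr}
\usepackage{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\renewcommand{\thesection}{\Alph{section}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Note}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Qlb}{\bar{\QQ}_{\ell}}
\newcommand{\Zlb}{\bar{\ZZ}_{\ell}}
\newcommand{\Dmod}{\mathscr{D}}
\newcommand{\Mmod}{\mathcal{M}}
\newcommand{\Ash}{A^{\natural}}
\newcommand{\derR}{\mathbf{R}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}
\newcommand{\pD}[1]{{}^{\mathfrak p}\mathrm{D}^{#1}}
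\newcommand{\Dbc}{\mathrm{D}^b_c}
\newcommand{\Dbh}{\mathrm{D}^b_h}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Holonomic D-modules on abelian varieties and discrete valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Schnell's structure theorem: on a complex abelian variety,
every component of a cohomology support locus of a holonomic complex is a linear
subvariety, and it contains a torsion point in the case of semisimple modules of
geometric origin. Linearity comes from Morse theory for a circle-valued function and
Nakayama's lemma. The argument applies to constructible complexes on any compact
complex torus, with coefficients of any characteristic. The torsion points come from
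the pigeonhole principle, applied to a Frobenius orbit. As an application, we recover
the description of the t-structure by codimension bounds.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Agenda}

In this paper, we give a new proof of the structure theorem for holonomic
$\Dmod$-modules on complex abelian varieties \cite[Theorem~2.2]{Sch15}. The theorem
extends results of Green and Lazarsfeld \cite{GL} and Simpson \cite{Sim} about the
cohomology of line bundles and rank one local systems on projective manifolds.

Schnell's proof shows that the cohomology support loci are algebraic in two different
moduli spaces, using the Fourier-Mukai transform of Laumon and Rothstein for one of
them. The conclusion is then drawn from two theorems in \cite{Sim}. The first
classifies the subsets that are algebraic in both spaces; the second produces torsion
points, and rests on transcendental number theory. Budur and Wang \cite{BW} have
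developed the same strategy in greater generality.

Parts of the theory have since been obtained in other ways. Torsion points can be
found with Hodge modules \cite{Sch12}. Kr\"amer and Weissauer \cite{KW} prove generic
vanishing with the Hard Lefschetz theorem and Tannakian categories. Bhatt, Schnell,
and Scholze \cite{BSS} have a short topological proof of generic vanishing, but their
linearity theorem needs geometric origin and the theory of weights. Esnault and Kerz
\cite{EK} prove a structure theorem by $\ell$-adic analysis, for sheaves that are
invariant under a Galois group.

Our proof of linearity stays on the space of characters, and needs only the basic
theory of constructible sheaves. We use neither the Fourier-Mukai transform nor
Simpson's theorems, and no Hodge theory, weights, or transcendence. The results are
stated in Sections~\ref{sec:intro-structure} to~\ref{sec:intro-perverse}. We do not
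revisit the theorems in \cite{Sch15} about the Fourier-Mukai transform itself or about
simple modules.

\subsection{The structure theorem}
\label{sec:intro-structure}

Let $A$ be a complex abelian variety, and $\Ash$ the group of line bundles with
integrable connection on $A$. The \emph{cohomology support loci} of a holonomic
complex $\Mmod \in \Dbh(\Dmod_A)$ are
\[
	S_m^k(A, \Mmod) = \bigl\{ (L, \nabla) \in \Ash \bigm|
		\dim H^k \bigl( A, \DR_A(\Mmod \otimes (L, \nabla)) \bigr) \geq m \bigr\},
\]
where $\DR_A$ is the analytic de Rham complex. A \emph{linear subvariety} of $\Ash$ is
a translate of the image of $B^{\natural} \to \Ash$, where $B$ is the quotient of $A$
by an abelian subvariety. It is \emph{arithmetic} if it contains a torsion point.

\begin{theorem}[Schnell] \label{thm:main}
Let $\Mmod \in \Dbh(\Dmod_A)$ and $k, m \in \ZZ$.
\begin{enumerate}[label=(\alph*)]
\item The set $S_m^k(A, \Mmod)$ is a union of finitely many linear subvarieties.
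\item They can be taken to be arithmetic if $\Mmod$ is a semisimple regular holonomic
module of geometric origin \cite[6.2.4]{BBD}.
\end{enumerate}
\end{theorem}

Here is the idea for (a). View an irreducible component $Z$ as a subvariety of the
space of characters of $\pi_1(A)$. Its generic point is a character $\rho$ with values
in the function field of $Z$. The order of $\rho$ along a divisor at infinity is a
class in $H^1(A, \ZZ)$, and hence the real part of a holomorphic one-form. This form
comes from a smallest quotient $B$ of $A$, where it has only finitely many critical
points with respect to any stratification. Morse theory then expresses \emph{each
individual Betti number} at $\rho$ as an Euler characteristic on $B$. Euler
characteristics are unchanged by twisting with local systems of rank one, and so $Z$ is
invariant under the characters of $B$. Since this holds for every divisor at infinity,
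$Z$ is linear.

Several of the ingredients have a history. Valuations were used to study subvarieties
of character groups by Bieri and Groves \cite{BG}. The closest precedent for our
argument is the work of Delzant \cite{Del}, who used valuations to describe the
support loci in degree one of a K\"ahler group, in any characteristic. Papadima and
Suciu \cite{PS} related valuations on support loci to Novikov homology in all degrees.
Liu, Maxim, and Wang \cite{LMW} obtained vanishing theorems from the circle-valued
Morse theory of a general holomorphic one-form. What we add is the passage to the
quotient $B$, followed by perverse truncation over the valuation ring. This turns the
usual Novikov inequalities into the exact formula \eqref{eq:key}.

For (b), we use the Galois invariance of the support loci, an idea that we take from
Esnault and Kerz \cite{EK}. Because (a) is already known at that point, the pigeonhole
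principle can replace their $\ell$-adic analysis.

\subsection{Codimension bounds}

The same formula also gives the following result \cite[Theorem~4.1]{Sch15}. It is
proved in the last chapter, and plays no role in the proof of Theorem~\ref{thm:main}.

\begin{theorem}[Schnell] \label{thm:codim}
A holonomic complex $\Mmod$ is concentrated in degrees $\leq 0$ if and only if
$\codim S_1^k(A, \Mmod) \geq 2k$ for all $k$. It is concentrated in degrees $\geq 0$
if and only if $\codim S_1^k(A, \Mmod) \geq -2k$ for all $k$.
\end{theorem}

Other proofs of these inequalities use the Hard Lefschetz theorem \cite{BSS} or, in
the \'etale setting, the growth of Betti numbers along isogenies \cite{RS}.

\subsection{Results about constructible complexes}
\label{sec:intro-perverse}

Now let $A = V/\Lambda$ be any compact complex torus, and $\kk$ any algebraically
closed field. A \emph{subtorus} is a closed connected complex subgroup
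$A' \subseteq A$; the group $\pi_1(A')$ is a direct summand of $\Lambda = \pi_1(A)$.
Put $\Char(A) = \operatorname{Hom}(\Lambda, \kk^{\ast})$, and call the cosets of the
subgroups $\Char(A/A')$ \emph{linear subvarieties}. For a commutative ring $R$ and a
character $\rho \colon \Lambda \to R^{\ast}$, we write $R_{\rho}$ for the local system
of free $R$-modules of rank one with monodromy $\rho$. For $K \in \Dbc(\kk_A)$, define
\[
	S_m^k(A, K) = \bigl\{ \rho \in \Char(A) \bigm|
		\dim H^k(A, K \otimes \kk_{\rho}) \geq m \bigr\}.
\]

\begin{theorem} \label{thm:c}
Let $K \in \Dbc(\kk_A)$ and $k, m \in \ZZ$.
\begin{enumerate}[label=(\alph*)]
\item The set $S_m^k(A, K)$ is Zariski closed, and its irreducible components are
linear subvarieties.
\item If $A$ is an abelian variety, $\kk = \CC$, and $K$ is a semisimple perverse
sheaf of geometric origin, then every component contains a torsion point.
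\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking flat sections gives an isomorphism of groups $\Ash \to \Char(A)$, compatible
with pullback along homomorphisms. It therefore matches the linear subvarieties and
the torsion points on the two sides. The complex $K = \DR_A(\Mmod)$ is constructible
by Kashiwara's theorem \cite[Theorem~4.6.3]{HTT}, whether or not $\Mmod$ is regular.
Since $L = \mathscr{O}_A \otimes_{\CC} \ker \nabla$ in the analytic topology, we have
$\DR_A(\Mmod \otimes (L, \nabla)) \simeq K \otimes \ker \nabla$. Thus
$S_m^k(A, \Mmod)$ corresponds to $S_m^k(A, K)$, and Theorem~\ref{thm:c} applies.
\end{proof}

\section{Morse theory over a valuation ring}

In this chapter, we compute the cohomology of a constructible complex over a
discretely valued field, after twisting by powers of a uniformizer.

\subsection{Facts about constructible complexes}
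\label{sec:facts}

We use three standard facts about complex-analytically constructible complexes on a
complex manifold. The coefficient ring $R$ is commutative, noetherian, and of finite
global dimension. References in this generality are \cite[Chapters~VIII and~X]{KS},
\cite{Schu}, and \cite[\S\S2--4]{MS}.

\begin{enumerate}[label=(F\arabic*)]
\item \label{F1}
Proper direct images, Verdier duality, and the perverse cohomology functors $\pH^j$
preserve constructibility. The cohomology of a constructible complex on a compact
subanalytic set is finitely generated. If $R$ is a domain, all these operations
commute with extension of scalars to its fraction field.

\item \label{F2}
Over a field, the Euler characteristic $\chi$ of a constructible complex on a compact
manifold depends only on the Euler characteristics of the stalks. In particular,
twisting by a local system of rank one does not change it.

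\item \label{F3}
Let $Q$ be a perverse sheaf of $R$-modules on $X$, constructible for a given Whitney
stratification. Let $f \colon X \to \RR$ be proper, and locally the real part of a
holomorphic function. Suppose that $f^{-1}[a,b]$ contains only finitely many
stratified critical points, none of them over $a$ or $b$. Then
\[
	H^i \bigl( f^{-1}[a,b], f^{-1}(a); Q \bigr) = 0 \quad \text{for $i \neq 0$.}
\]
\end{enumerate}

Fact \ref{F3} is the version for sheaves of the statement that
$\re(z_1^2 + \dotsb + z_n^2)$ has Morse index $n$. We recall why it holds. By the
Morse lemma for sheaves \cite[\S5.4]{KS}, \cite[\S3.1]{MS}, the relative cohomology
complex is an iterated extension of the complexes
$(\derR\Gamma_{\{f \geq f(x)\}} Q)_x$ at the critical points $x$. Write
$f - f(x) = \re h$ near $x$, with $h(x) = 0$. The complex at $x$ is then the stalk of
the vanishing cycles $\phi_h Q[-1]$ \cite[Lemma~1.3.2]{Schu}. This is a perverse sheaf
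\cite[\S4]{MS} supported at $x$, and so it sits in degree zero.

\subsection{Critical points}

Let $B$ be a compact complex torus. A homomorphism $\xi \colon \pi_1(B) \to \ZZ$
extends to a real linear function on the universal cover, and so induces a map
$B \to \RR/\ZZ$. The differential of this map is the real part of a unique holomorphic
one-form $\omega_{\xi}$. On a complex subspace, $\omega_{\xi}$ vanishes if and only if
its real part does. In particular, $\omega_{\xi}$ vanishes on a subtorus $B'$ exactly
when $\xi$ vanishes on $\pi_1(B')$.

\begin{definition}
A holomorphic one-form on $B$ is \emph{nondegenerate} if its restriction to every
nonzero subtorus is nonzero. We call $\xi$ nondegenerate if $\omega_{\xi}$ is.
\end{definition}

The argument for the next lemma is familiar from the study of Gauss maps; see for
example \cite[\S3.1]{DHL}.

\begin{lemma} \label{lem:finite}
Let $\omega$ be nondegenerate, and fix a complex-analytic Whitney stratification of
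$B$. There are only finitely many points $x \in B$ at which $\omega$ vanishes on the
tangent space to the stratum through $x$.
\end{lemma}

\begin{proof}
By Whitney's condition (a), the union of the conormal bundles of the strata is a
closed analytic subset of $T^{\ast} B$. Its preimage under the section $\omega$ is the
set in question, which is therefore compact and analytic. Let $Y$ be an irreducible
component. A dense open subset of the smooth locus $Y_{\mathrm{reg}}$ lies in a single
stratum, and so $\omega$ restricts to zero on $Y_{\mathrm{reg}}$.

The images of the maps
\[
	Y^{2n} \to B, \quad (y_1, y_1', \dotsc, y_n, y_n') \mapsto \sum_j (y_j - y_j'),
\]
form an increasing sequence of irreducible analytic sets. For large $n$, they are thus
equal to a subtorus $B'$. Since $\omega$ is translation invariant, its pullback to
$Y_{\mathrm{reg}}^{2n}$ is a signed sum of pullbacks from the factors, hence zero. The
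map $Y_{\mathrm{reg}}^{2n} \to B'$ is a submersion at some point, and so $\omega$
vanishes on $B'$. Therefore $B' = 0$, and $Y$ is a point.
\end{proof}

\subsection{Betti numbers as Euler characteristics}

Let $R$ be a discrete valuation ring with uniformizer $t$ and fraction field $F$. Call
$E \in \Dbc(F_B)$ \emph{integral} if $E \simeq Q \otimes_R F$ for some
$Q \in \Dbc(R_B)$. By \ref{F1}, the dual and the perverse cohomology sheaves of an
integral complex are integral. If $E$ is perverse, we may take $Q$ to be perverse, by
replacing it with $\pH^0 Q$. We write $t^{\xi}$ for the character
$\lambda \mapsto t^{\xi(\lambda)}$.

\begin{proposition} \label{prop:key}
If $E \in \Dbc(F_B)$ is integral and $\xi \colon \pi_1(B) \to \ZZ$ is nondegenerate,
then for every $k \in \ZZ$,
\[
	\dim_F H^k(B, E \otimes F_{t^{\xi}}) = \chi(B, \pH^k E).
\]
\end{proposition}

\begin{proof}
It is enough to show that an integral perverse sheaf $P$ satisfies
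\begin{equation} \label{eq:vanishing}
	H^i(B, P \otimes F_{t^{\xi}}) = 0 \quad \text{for $i \neq 0$.}
\end{equation}
Indeed, the perverse spectral sequence then identifies $H^k(B, E \otimes F_{t^{\xi}})$
with $H^0(B, \pH^k E \otimes F_{t^{\xi}})$, whose dimension is $\chi(B, \pH^k E)$ by
\eqref{eq:vanishing} and \ref{F2}. Verdier duality preserves integrality and replaces
$\xi$ by $-\xi$, and so we only need to treat $i > 0$.

Write $P = Q \otimes_R F$ with $Q$ perverse, and choose a Whitney stratification for
$Q$. By Lemma~\ref{lem:finite}, the map $B \to \RR/\ZZ$ defined by $\xi$ has finitely
many stratified critical points. Choose $c \in \RR$ so that the fiber $B_c$ contains
none of them, and cut $B$ open along $B_c$. More precisely, the covering space
$X = B \times_{\RR/\ZZ} \RR$ of $B$ has a proper map $f \colon X \to \RR$, and we set
$W = f^{-1}[c, c+1]$. The projection $q \colon W \to B$ glues the two ends of $W$ to
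$B_c$. For every sheaf $G$ on $B$, we get an exact sequence
\[
	0 \to G \to q_{\ast} q^{\ast} G \to G|_{B_c} \to 0,
\]
in which the last map is the difference of the restrictions to the two ends.

The local system $F_{t^{\xi}}$ is pulled back from the circle, where it has monodromy
$t$. It becomes trivial on $W$, and the two resulting trivializations on $B_c$ differ
by the factor $t$. We therefore have a long exact sequence
\[
	\dotsb \to H^i(B, P \otimes F_{t^{\xi}}) \to H^i(W, q^{\ast} Q) \otimes_R F
	\xrightarrow{\,a_i - t b_i\,} H^i(B_c, Q) \otimes_R F \to \dotsb
\]
Here $a_i, b_i \colon H^i(W, q^{\ast} Q) \to H^i(B_c, Q)$ are the restrictions to the
two ends, in a suitable order. They are maps of finitely generated $R$-modules.

By \ref{F3}, applied to $f$ or to $-f$, the map $a_i$ is surjective for $i \geq 0$ and
bijective for $i \geq 1$. By Nakayama's lemma, $a_i - t b_i$ is also surjective for
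$i \geq 0$. For $i \geq 1$, its source and target have the same rank, and so it
becomes bijective over $F$. The long exact sequence now gives \eqref{eq:vanishing} for
$i > 0$.
\end{proof}

\begin{note}
Integrality cannot be dropped, as one sees by taking $E = F_{t^{-\xi}}$ on an elliptic
curve.
\end{note}

\section{The structure theorem}

We now prove Theorem~\ref{thm:c}. The first half is obtained by applying
Proposition~\ref{prop:key} at the generic point of a component.

\subsection{Characters with values in a field}
\label{sec:characters}

Fix $K \in \Dbc(\kk_A)$. The group $\Char(A)$ is the set of closed points of
$\Spec \kk[\Lambda]$. For an extension field $F$ of $\kk$, an $F$-valued point of this
scheme is a character $\rho \colon \Lambda \to F^{\ast}$. Let
$e \colon \Lambda \to \kk[\Lambda]^{\ast}$ be the tautological character, and put
\[
	M(K) = \derR\Gamma \bigl( A, K \otimes \kk[\Lambda]_e \bigr).
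\]
This complex has bounded and finitely generated cohomology by \ref{F1}. Since
$\kk[\Lambda]$ is regular, it is perfect. By the projection formula, its derived fiber
at $\rho$ is $\derR\Gamma(A, K \otimes F_{\rho})$. Semicontinuity thus gives the
well-known fact that $S_m^k(A, K)$ is Zariski closed, and shows that
\begin{equation} \label{eq:points}
	\text{$\rho$ is an $F$-valued point of $S_m^k(A, K)$}
	\ \Longleftrightarrow \ \dim_F H^k(A, K \otimes F_{\rho}) \geq m.
\end{equation}

Now fix $\rho \colon \Lambda \to F^{\ast}$, and let $v$ be a discrete valuation of $F$
that is trivial on $\kk$, with valuation ring $R$ and uniformizer $t$. Then
\[
	\rho = u \cdot t^{\xi}, \quad \text{where $\xi = v \circ \rho \colon \Lambda \to \ZZ$
	and $u \colon \Lambda \to R^{\ast}$.}
\]
Let $A_v$ be the sum of all subtori of $A$ on which $\omega_{\xi}$ vanishes, and let
$p \colon A \to B = A/A_v$ be the quotient. By construction, $\xi$ descends to a
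nondegenerate homomorphism $\pi_1(B) \to \ZZ$. The complex
\[
	E = \derR p_{\ast}(K \otimes F_u) \simeq \derR p_{\ast}(K \otimes R_u) \otimes_R F
\]
is integral. So is $E \otimes F_{\eta}$ for every $\eta \in \Char(B)$, because
$\kk^{\ast} \subseteq R^{\ast}$. The projection formula gives
$H^k(A, K \otimes F_{\eta\rho}) \simeq H^k(B, E \otimes F_{\eta} \otimes F_{t^{\xi}})$.
From Proposition~\ref{prop:key} and \ref{F2}, we conclude that
\begin{equation} \label{eq:key}
	\dim_F H^k(A, K \otimes F_{\eta\rho}) = \chi(B, \pH^k E)
	\quad \text{for every $\eta \in \Char(A/A_v)$.}
\end{equation}
The right-hand side does not depend on $\eta$.

\subsection{Linearity}

We can now show that each component is a coset.

\begin{proof}[Proof of Theorem~\ref{thm:c}(a)]
Let $Z$ be an irreducible component of $S = S_m^k(A, K)$, let $F$ be its function
field, and let $\rho \colon \Lambda \to F^{\ast}$ be its generic point. Thus
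$\rho(\lambda)$ is the function $\psi \mapsto \psi(\lambda)$ on $Z$. Choose a normal
projective variety with function field $F$, and let $v$ range over the valuations
given by its prime divisors. Since $\Lambda$ is finitely generated, $A_v = A$ for all
but finitely many $v$.

By \eqref{eq:points} and \eqref{eq:key}, the character $\eta\rho$ is an $F$-valued
point of $S$ for every $\eta \in \Char(A/A_v)$. It is the generic point of $\eta Z$,
and so $\eta Z \subseteq S$. The irreducible set $\Char(A/A_v) \cdot Z$ therefore lies
between $Z$ and $S$, and must be equal to $Z$.

Let $A_0$ be the identity component of $\bigcap_v A_v$, so that
$\pi_1(A_0) = \bigcap_v \pi_1(A_v)$. The group $\Lambda/\pi_1(A_0)$ embeds into
$\bigoplus_v \Lambda/\pi_1(A_v)$, and $\kk^{\ast}$ is divisible. Hence
$T = \Char(A/A_0)$ is generated by the subgroups $\Char(A/A_v)$, and $T \cdot Z = Z$.

On the other hand, for $\lambda \in \pi_1(A_0)$, we have $v(\rho(\lambda)) = 0$ for
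every $v$. A rational function without zeros or poles on a normal projective variety
is constant. All the characters in $Z$ thus have the same restriction to
$\pi_1(A_0)$, which means that $Z$ lies in a single coset of $T$. Being invariant
under $T$, it is equal to that coset.
\end{proof}

\subsection{Objects of geometric origin}

In this section, $A$ is an abelian variety and $\kk = \CC$. By definition
\cite[6.2.4]{BBD}, the simple perverse sheaves of geometric origin are obtained from
the constant sheaf on a point by repeatedly applying one of the six operations and
taking a simple constituent of a perverse cohomology sheaf. The semisimple ones are
their finite direct sums.

An isomorphism $\CC \simeq \Qlb$ lets us compare these with \'etale sheaves. For a
complex algebraic variety $X$, the functor from constructible \'etale
$\Qlb$-complexes to complexes on $X(\CC)$ is fully faithful, and commutes with the six
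operations and with perverse cohomology \cite[6.1.2]{BBD}. It takes simple perverse
sheaves to simple ones, because these are intermediate extensions of irreducible local
systems, and the topological fundamental group is dense in the \'etale one. If $X$ has
a model over a subfield $k_0 \subseteq \CC$, then $\Aut(\CC/k_0)$ acts on the scheme
$X$, and hence on \'etale sheaves. The following lemma is well known
\cite[\S1.1]{EK}.

\begin{lemma} \label{lem:orbit}
Fix an isomorphism $\CC \simeq \Qlb$ of coefficient fields. A semisimple perverse
sheaf $K$ of geometric origin on $X$ comes from an \'etale perverse sheaf. Moreover,
$X$ has a model over a finitely generated field $k_0$ such that the isomorphism class
of $K$ has a finite orbit under $\Aut(\CC/k_0)$.
\end{lemma}

\begin{proof}
Both assertions hold for the constant sheaf on a point, and pass to direct sums. The
first is preserved at each step of the construction by the comparison theorem. For the
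second, enlarge $k_0$ so that the finitely many varieties and morphisms in the
construction are defined over it. The six operations and the functors $\pH^j$ then
commute with $\Aut(\CC/k_0)$, and so they preserve finiteness of orbits. So does
passing to a simple constituent, because a perverse sheaf has only finitely many.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:c}(b)]
By part (a), the components of $S = S_m^k(A, K)$ are cosets of finitely many subgroups
$T_j = \Char(A/A_j)$. Let $Z$ be one of them, and choose a point $\rho \in Z$ that
lies on no other component.

We first make $\rho$ into an \'etale local system. By Noether normalization, there is
an integer $N \geq 1$ such that the ring $\ZZ[1/N][\rho(\Lambda)]$ is integral over a
polynomial ring $\ZZ[1/N][x_1, \dotsc, x_d]$. Take a prime $\ell \nmid N$, and an
isomorphism $\CC \simeq \Qlb$ that sends the $x_i$ to algebraically independent
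elements of $\ZZ_{\ell}$. Then $\rho$ belongs to the subgroup
\[
	U = \operatorname{Hom}(\Lambda, \Zlb^{\ast}) \subseteq \Char(A).
\]
Each element of $U$ takes values in the units of a finite extension of $\ZZ_{\ell}$.
It therefore extends uniquely to a continuous character of the \'etale fundamental
group $\hat{\Lambda} = \varprojlim A[n]$.

Next, we choose a Frobenius element. Take $k_0$ as in Lemma~\ref{lem:orbit}, large
enough that the abelian varieties $A_j \subseteq A$ are defined over it. Spread them
out to abelian schemes over a normal finitely generated $\ZZ[1/\ell]$-algebra with
fraction field $k_0$. Let $\sigma \in \Aut(\CC/k_0)$ extend a Frobenius element at a
closed point, with residue field $\mathbb{F}_q$. On the Tate module $T_{\ell} A_j$,
it acts as the Frobenius endomorphism $\varphi$ of the reduction of $A_j$. For
$n \geq 1$, the kernel of $\varphi^n - 1$ is the finite group of
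$\mathbb{F}_{q^n}$-points, and so $\varphi^n - 1$ is an isogeny. Hence
\begin{equation} \label{eq:index}
	\text{$(\sigma^n - 1) T_{\ell} A_j$ has finite index in $T_{\ell} A_j$ for every
	$n \geq 1$.}
\end{equation}
After replacing $\sigma$ by a power, we also have $\sigma^{\ast} K \simeq K$. An
automorphism of the scheme $A$ preserves \'etale cohomology. The automorphism
$\psi \mapsto \psi \circ \sigma$ of the group $U$ therefore maps $S \cap U$ onto
itself. It also maps each $T_j \cap U$ onto itself.

By the pigeonhole principle, two of the characters $\rho \circ \sigma^a$ and
$\rho \circ \sigma^{a+n}$, with $n \geq 1$, lie in the same component of $S$, say a
coset of $T_j$. They agree on $\pi_1(A_j)$, and so $\rho$ is trivial on
$(\sigma^n - 1) T_{\ell} A_j$. By \eqref{eq:index}, it has finite order on
$T_{\ell} A_j$. It also has finite order on the prime-to-$\ell$ part of
$\hat{\Lambda}$, since its image has an open pro-$\ell$ subgroup. Thus $\rho$ has
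finite order on the direct summand $\pi_1(A_j)$ of $\Lambda$, and the coset
$\rho T_j$ contains a torsion point.

It remains to see that $\rho T_j \subseteq Z$. We know that
$(\rho \circ \sigma^a) \cdot (T_j \cap U) \subseteq S$, and applying $\sigma^{-a}$
gives $\rho \cdot (T_j \cap U) \subseteq S$. The subgroup $T_j \cap U$ contains all
torsion points of $T_j$, and so it is Zariski dense in $T_j$. Hence $\rho T_j$ is an
irreducible subset of $S$ through $\rho$. By the choice of $\rho$, it lies in $Z$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Codimension bounds}

In this last chapter, we deduce Theorem~\ref{thm:codim} from \eqref{eq:key}. The
inductions along quotient maps are in the spirit of \cite{KW} and \cite{Sch15}.
Throughout, $A$ is an abelian variety and $K \in \Dbc(\CC_A)$.

\subsection{Vanishing and nonvanishing}

Let $F$ be a finitely generated extension of $\CC$. For a character
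$\rho \colon \Lambda \to F^{\ast}$, let $r(\rho)$ be the largest dimension of a
subtorus $A'$ with $\rho(\pi_1(A')) \subseteq \CC^{\ast}$. If $\rho$ is the generic
point of a linear subvariety $Z$, then $\codim Z = 2r(\rho)$.

\begin{lemma} \label{lem:vanishing}
If $K \in \pD{\leq 0}$, then $H^k(A, K \otimes F_{\rho}) = 0$ for $k > r(\rho)$. If
$K \in \pD{\geq 0}$, the same holds for $k < -r(\rho)$.
\end{lemma}

\begin{proof}
By duality, it suffices to prove the first assertion. Put $r = r(\rho)$, and use
induction on $\dim A$. If $r = \dim A$, this is the usual bound on the cohomology of a
perverse sheaf \cite[4.2.4]{BBD}. Otherwise, some $\rho(\lambda)$ is nonconstant, and
so there is a valuation $v$ with $A_v \neq A$. We use the notation of
Section~\ref{sec:characters}. By \eqref{eq:key}, it is enough to show that
$E \in \pD{\leq r}$.

Let $y$ be a general point of a $d$-dimensional component of $\Supp \shH^j E$. The
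support of $\shH^i K$ has dimension $\leq -i$, and so it meets $p^{-1}(y)$ in
dimension $\leq -i-d$. The restriction of $K$ to this fiber thus lies in
$\pD{\leq -d}$. The fiber is a translate of $A_v$, and $u = \rho$ on $\pi_1(A_v)$.
Proper base change and induction give $j \leq r - d$, as required.
\end{proof}

\begin{lemma} \label{lem:nonvanishing}
If all the sets $S_1^k(A, K)$ are empty, then $K = 0$.
\end{lemma}

\begin{proof}
We use induction on $\dim A$; the case $A = 0$ is clear. Suppose that $A$ has a
nonzero proper subtorus $A'$, and let $p \colon A \to A/A'$ be the quotient. By the
projection formula and induction, $\derR p_{\ast}(K \otimes \CC_{\psi}) = 0$ for all
$\psi \in \Char(A)$. Every character of $\pi_1(A')$ extends to $\Lambda$. Base change
and induction then show that $K$ vanishes on each fiber of $p$.

Now let $A$ be simple; compare \cite[Proposition~10.1]{KW}. At the generic point
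$\rho$ of $\Char(A)$, we have $r(\rho) = 0$. Lemma~\ref{lem:vanishing} and the
perverse spectral sequence give
$\chi(A, \pH^k K) = \dim H^k(A, K \otimes F_{\rho}) = 0$ for all $k$. By the index
formula \cite{FK}, the Euler characteristic of a perverse sheaf is the sum, with
positive multiplicities, of the degrees of the components of its characteristic cycle
over $H^0(A, \Omega_A^1)$. Every nonzero one-form on $A$ is nondegenerate, and so by
Lemma~\ref{lem:finite}, each component other than the zero section has positive
degree. It follows that $K$ has locally constant cohomology sheaves. If $K \neq 0$,
the lowest nonzero one contains some $\CC_{\psi}$, because $\Lambda$ is commutative.
Then $K \otimes \CC_{\psi^{-1}}$ has nonzero cohomology, which is a contradiction.
\end{proof}

\subsection{Description of the t-structure}

The two lemmas give the two directions of the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:codim}]
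The functor $\DR_A$ takes holonomic modules to perverse sheaves
\cite[Theorem~4.6.6]{HTT}, and nonzero ones to nonzero ones
\cite[Theorem~11.3.3]{KS}. In view of Verdier duality, it is thus enough to show that
$K \in \pD{\leq 0}$ if and only if $\codim S_1^k(A, K) \geq 2k$ for all $k$.

Suppose that $K \in \pD{\leq 0}$, and let $\rho$ be the generic point of a component
$Z$ of $S_1^k(A, K)$. Since $Z$ is linear, Lemma~\ref{lem:vanishing} gives
$2k \leq 2r(\rho) = \codim Z$.

Conversely, suppose that the inequalities hold and that $K \neq 0$. Let
$P = \pH^n K$ be the highest nonzero perverse cohomology sheaf. The support of $M(P)$
is $\bigcup_k S_1^k(A, P)$, which is nonempty by Lemma~\ref{lem:nonvanishing}. Let $Z$
be a component, with generic point $\rho$; it is linear, of codimension $2r$ for
$r = r(\rho)$. The localization of $M(P)$ at $\rho$ is a complex over a regular local
ring of dimension $2r$, with cohomology of finite length. Let $a \leq b$ be the lowest
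and highest degrees in which this cohomology is nonzero. By the Koszul resolution, the
derived fiber $\derR\Gamma(A, P \otimes F_{\rho})$ has nonzero cohomology in degrees
$a - 2r$ and $b$. Lemma~\ref{lem:vanishing} gives $a - 2r \geq -r$ and $b \leq r$.
Hence $a = b = r$, and $H^r(A, P \otimes F_{\rho}) \neq 0$.

The same lemma, applied to the perverse truncation of $K$ in degrees $\leq n-1$, shows
that $H^{n+r}(A, K \otimes F_{\rho})$ maps onto this group. Therefore
$Z \subseteq S_1^{n+r}(A, K)$. This gives $2r \geq 2(n+r)$, and so $n \leq 0$.
\end{proof}

\end{document}
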